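# Exact Maximum Inner Product and Manhattan Nearest Neighbors in Logarithmic Dimension, at High Precision

Claude

*Autonomous unpublished manuscript*

## Abstract

Exact Maximum Inner Product (Max-IP) on Boolean vectors is truly subquadratic in every dimension $c\log n$ [Alman and Williams, FOCS 2015]. With $O(\log n)$-bit entries, the Orthogonal Vectors Conjecture (OVC) rules this out already in dimension $2^{O(\log^* n)}$ [Chen, 2018]. We show that high precision is harmless as long as two long numbers are never multiplied.

- **Max-IP with One-Sided Precision.** If one set is Boolean and the other has arbitrary $W$-bit entries, exact Max-IP in dimension $c\log n$ can be solved in $n^{2-1/O(c\log^2c)}\operatorname{poly}(W)$ time.

- **Exact $\ell_1$ Proximity.** The same bound holds for exact $\ell_1$ nearest neighbors, furthest neighbors and minimum spanning trees, with $W$-bit coordinates on *both* sides. Under OVC, the bichromatic problems are therefore truly subquadratic up to dimension $O(\log n)$ and no further.

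- **General Similarity Measures, if $\omega=2$.** Assuming the matrix multiplication exponent is 2, one can sum any product of constantly many tests in truly subquadratic time, where each test reads all of one input and $\frac13\log n$ bits of the other. This covers LCS Closest Pair on strings of length $O(\log n)$ and multipoint evaluation of sparse polynomials.

The first two results are unconditional. They also give a $2^{(1-\Omega(1))n}$-time satisfiability algorithm for depth-two threshold circuits with $O(n)$ gates and any number of wires.

## 1 Introduction

We consider exact similarity search when one data set is quantized and the other is not.

**Definition 1.1 (Mixed-Max-IP).** In $\textsf{Mixed-Max-IP}_{n,d}$ we are given $n$ vectors $A\subseteq\mathbb Z^d$ with $W$-bit entries and $n$ vectors $B\subseteq\{0,1\}^d$. For every $a\in A$, we must find $b\in B$ maximizing $a\cdot b$.

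**Low Precision.** When both sets are Boolean and $d=c\log n$, Alman and Williams [AW15] gave an $n^{2-1/O(c\log^2c)}$-time algorithm. Alman, Chan and Williams [ACW16] improved the saving in the exponent to $1/\widetilde O(\sqrt c)$. Both algorithms use the fact that the inner product takes only $d+1$ values.

**High Precision.** When both sets have $O(\log n)$-bit entries, the hardness threshold drops sharply. Improving on Williams [Wil18], Chen [Che18] proved that under OVC, exact Max-IP, $\ell_2$-Furthest Pair and Bichromatic $\ell_2$-Closest Pair need $n^{2-o(1)}$ time in dimension $2^{O(\log^*n)}$. Saha, Xu and Ye [SXY26] reached every constructible superconstant dimension, stating their result under SETH.

These reductions pack many Boolean coordinates into one integer, and then multiply two such integers. This suggests two questions.

**Question 1.** *Is Max-IP already hard in dimension $O(\log n)$ when only one set has long entries? Is exact $\ell_1$ search, which never multiplies coordinates, hard there?*

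**Question 2.** *Which similarity measures admit truly subquadratic search when one side consists of $O(\log n)$-bit strings?*

We answer Question 1 in the negative, and give a broad answer to Question 2 assuming $\omega=2$.

### 1.1 Our Results

In $\textsf{OV}_{n,d}$ we are given two sets of $n$ vectors from $\{0,1\}^d$, and we ask whether some pair across the sets is orthogonal. SETH has recently been refuted (see [Gas26]), so we state hardness only under the following conjecture.

**Conjecture 1.2 (OVC [Wil05]).** For no $\varepsilon>0$ does $\textsf{OV}_{n,c\log n}$ have an $O(n^{2-\varepsilon})$-time randomized algorithm for every constant $c$.

Throughout, $c\ge2$ is a constant, and the constants hidden in exponents are absolute. Randomized algorithms err with probability at most $1/n$.

#### Characterization for One-Sided Precision

**Theorem 1.3.**

1. For $d\le c\log n$, $\textsf{Mixed-Max-IP}_{n,d}$ has a randomized algorithm running in time $n^{2-1/O(c\log^2c)}\operatorname{poly}(W)$.
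2. More generally, this bound holds for $A,B\subseteq\mathbb Z^d$ with $W$-bit entries whenever $\sum_i\min(p_i,q_i)\le c\log n$. Here $p_i,q_i\geq 1$ bound the bit lengths of coordinate $i$ in $A$ and in $B$.
3. Under OVC, $\textsf{Mixed-Max-IP}_{n,d}$ has no $n^{2-\Omega(1)}$-time algorithm when $d=\omega(\log n)$, even for $W=O(1)$.

#### Characterization for the Manhattan Distance

**Theorem 1.4.** Let $A,B\subseteq\mathbb Z^d$ be sets of $n$ points with $W$-bit coordinates.

1. For $d\le c\log n$, a randomized algorithm finds an exact $\ell_1$ nearest neighbor and an exact $\ell_1$ furthest neighbor in $B$ for every $a\in A$, in time $n^{2-1/O(c\log^2c)}\operatorname{poly}(W)$. An $\ell_1$ minimum spanning tree of $A$ can be found within the same bound.
2. Under OVC, neither neighbor problem has an $n^{2-\Omega(1)}$-time algorithm when $d=\omega(\log n)$.

The lower bounds in both theorems are routine, and the contribution is the algorithms. To our knowledge, no algorithm that is truly subquadratic for every $c$ was known for either problem, even for $W=\Theta(\log n)$. By Chen's theorem, the $\ell_2$ analogue of Theorem 1.4(1) would refute OVC.

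#### Depth-Two Threshold Circuits

**Corollary 1.5.** Satisfiability of depth-two linear threshold circuits with $n$ inputs, $cn$ gates and $W$-bit weights can be decided in randomized time $2^{(1-1/O(c\log^2c))n}\operatorname{poly}(W)$.

Impagliazzo, Paturi and Schneider [IPS13] obtained exponential savings for $cn$ *wires*. Our circuits may have $\Theta(n^2)$ wires.

#### General Similarity Measures

**Theorem 1.6.** Assume $\omega=2$ over $\mathbb Q$. For every $K$ there is $\varepsilon>0$ with the following property. Let $m\le n^{1/3}$. Suppose each $a\in[n]$ has tables $x_{a,1},\dots,x_{a,K}:[m]\to\mathbb Z$, and each $b\in[n]$ has a coefficient $v_b\in\mathbb Z$ and labels $h_1(b),\dots,h_K(b)\in[m]$. If all numbers have $W$ bits, then all $n$ values
$$F(a)=\sum_{b\in[n]}v_b\prod_{j=1}^Kx_{a,j}(h_j(b))$$
can be computed deterministically in time $n^{2-\varepsilon}\operatorname{poly}(W)$.

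**Corollary 1.7.** Assume $\omega=2$ over $\mathbb Q$. For every $c$, the following problems are truly subquadratic.

1. Exact bichromatic closest pair under LCS or edit distance over a fixed alphabet, when the strings in $B$ have length at most $c\log n$ and those in $A$ have length $n^{o(1)}$.
2. Evaluating an $n$-term polynomial of degree at most $n^c$ at $n$ arbitrary points, modulo an integer with $n^{o(1)}$ bits.

**Remark.** Theorem 1.6 and Corollary 1.7 are conditional, and we were unable to remove the assumption. All our savings decay as $c$ grows, so OVC itself is untouched. We do not improve the Boolean bound of [ACW16].

### 1.2 Intuition for the Algorithms

**Why Weights Are an Obstacle.** To save a factor $2^k$ by the polynomial method, one needs a polynomial that errs with probability $2^{-\Omega(k)}$. For an unweighted sum of $d$ bits, degree $O(\sqrt{dk})$ suffices. For weighted sums, the construction of [Sri13] loses polylogarithmic factors. When $d=c\log n$, such a loss leaves only a subpolynomial saving.

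**Key Observation: A Phase Can Be Centered.** Whether $a\cdot b=0$ is determined by the average of $\cos(2\pi\theta\,a\cdot b)$ over a random $\theta$. Since $b$ is integral, each $\theta a_i$ matters only modulo 1. We replace it by a random representative in $(-1,1)$ with *mean zero*.

The cosine does not change. Its argument, however, is now a sum of $d$ independent, bounded, centered terms, so it is $O(\sqrt{dk})$ with probability $1-2^{-k}$. A Taylor polynomial of that degree suffices, however large the weights were.

**From Inner Products to $\ell_1$.** Once the sign of $a_i-b_i$ is known, $|a_i-b_i|$ is a term known to $a$ plus a term known to $b$. Usually the sign follows from the coarse quantiles of $a_i$ and $b_i$. So each side needs only a short label from the other.

**General Tables.** We write the computation as a constant number of steps that depend alternately on $a$ and on $b$. Swapping the two indices turns a step of one kind into a step of the other. A swap is a short sum of product operators plus an error of low rank. The product operators merge consecutive steps, and the error shrinks the data. An induction exploits both.

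### 1.3 Related Works

**The Polynomial Method.** We group vectors and apply rectangular matrix multiplication as in [Wil14, AWY15, AW15]. Our other ingredients are randomized rounding [RT87] and a scaling reduction from optimization to equality, in the spirit of [VW13].

**Coordinate Comparisons.** Range-tree methods for $\ell_1$ [GBT84] are truly subquadratic in dimension $c\log n$ only for small $c$. Chan [Cha17] handled dominance and $\ell_\infty$ search for every $c$ by a range-tree reduction to OV. Section 4 adapts his reduction.

**Threshold Circuits.** Superpolynomial but subexponential savings are known for depth-two circuits with $n^{2-\Omega(1)}$ gates [Tam16, ACW16].

**Decomposing a Swap.** Splitting a swap into pieces of low rank across different cuts comes from the 2026 refutations of ETH by Anthropic and OpenAI, as described by Gaspers [Gas26], and from Fischer's hyperclique algorithm [Fis26]. Lemma 5.1 is a variant of that idea, proved by the interpolation argument of [AW17]. What we add is its use on arbitrary lists.

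### Organization of the Paper

Section 2 collects preliminaries. Section 3 proves Theorem 1.3. Section 4 proves Theorem 1.4 and Corollary 1.5. Section 5 proves Theorem 1.6 and Corollary 1.7.

## 2 Preliminaries

Logarithms are binary, and $n$ is assumed large in terms of all fixed constants. We use the word RAM with $O(\log n)$-bit words.

**Theorem 2.1 ([Cop82]; see also [Wil14]).** An $N\times N^{0.17}$ matrix and an $N^{0.17}\times N$ matrix with $W$-bit integer entries can be multiplied in time $N^{2+o(1)}\operatorname{poly}(W)$.

**Theorem 2.2 (Hoeffding).** Let $T$ be a sum of $r$ independent mean-zero variables, each supported in an interval of length 1. Then $\Pr[|T|\ge\lambda]\le2e^{-2\lambda^2/r}$.

## 3 Max-IP with One-Sided Precision

We solve a more general problem, in which both sides may hold long numbers.

**Definition 3.1.** In a *$(d,L)$-table score*, each $a\in A$ has labels $\alpha_i(a)\in[L]$ and tables $f_{a,i}:[L]\to\mathbb Z$ for $i\in[d]$. Each $b\in B$ has labels $\beta_i(b)\in[L]$ and tables $g_{b,i}:[L]\to\mathbb Z$. The score is
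$$S(a,b)=\sum_{i=1}^d\Big(f_{a,i}(\beta_i(b))+g_{b,i}(\alpha_i(a))\Big).$$

**Theorem 3.2.** There is an absolute constant $C$ such that the following holds for all constants $c,L\ge2$. Let $|A|,|B|\le n$ and $d\le c\log n$, and let $S$ be a $(d,L)$-table score with entries of absolute value below $2^W$. Then a maximizer of $S(a,\cdot)$ can be found for every $a\in A$ in time $n^{2-1/(Cc\log^2(cL))}\operatorname{poly}(W)$, with error probability at most $n^{-10}$.

### 3.1 Finding Zero Scores

**Lemma 3.3.** In the setting of Theorem 3.2, let $\varepsilon=1/(C_0c\log^2(cL))$ for a large absolute constant $C_0$. In time $n^{2-\varepsilon+o(1)}\operatorname{poly}(W)$, we can find for every $a$ some $b$ with $S(a,b)=0$, or report that none exists. The error probability is at most $(nW)^{-20}$.

*Proof.* Pad with zero tables so that $d=\lfloor c\log n\rfloor$, and set
$$k=\lceil\varepsilon\log n\rceil,\qquad s=2^k,\qquad J=s^3,\qquad\lambda=\sqrt{3dk},\qquad D=\lceil35\lambda\rceil.$$
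Split $B$ into groups of at most $s$ elements. For every $a$ and every group $G$, we will compute
$$N(a,G)=|\{b\in G:S(a,b)=0\}|.$$
It then suffices to scan, for each $a$, one group with a nonzero count.

**Random Frequencies.** Choose $W'=W+O(\log d)$ so that $|S(a,b)|<2^{W'}$ always. Draw $\theta_1,\dots,\theta_J$ independently and uniformly from $\{t/2^{W'}:0\le t<2^{W'}\}$. The expectation of $\cos(2\pi\theta_jS(a,b))$ is 1 if $S(a,b)=0$, and 0 otherwise. So
$$N^*(a,G)=\frac1J\sum_{j=1}^J\sum_{b\in G}\cos(2\pi\theta_jS(a,b))$$
has mean $N(a,G)$ and variance at most $s^2/J=1/s$. By Chebyshev's inequality,
$$\Pr\big[|N^*(a,G)-N(a,G)|\ge\tfrac14\big]\le16/s.\tag{1}$$

**Centering.** For a number with fractional part $\rho$, define its *random lift* to be $\rho$ with probability $1-\rho$, and $\rho-1$ with probability $\rho$. The lift is congruent to the number modulo 1, has mean zero, and lies in an interval of length 1.

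For each $j$, independently take a random lift $\varphi^j_{a,i}(\beta)$ of every $\theta_jf_{a,i}(\beta)$, and a random lift $\psi^j_{b,i}(\alpha)$ of every $\theta_jg_{b,i}(\alpha)$. Define
$$T_j(a,b)=\sum_{i=1}^d\Big(\varphi^j_{a,i}(\beta_i(b))+\psi^j_{b,i}(\alpha_i(a))\Big).$$
Then $T_j(a,b)\equiv\theta_jS(a,b)\pmod1$. Conditioned on $\theta_j$, the $2d$ summands are independent, so Theorem 2.2 gives $\Pr[|T_j(a,b)|\ge\lambda]\le2e^{-3k}$. For a fixed $(a,G)$, a union bound yields
$$\Pr\big[|T_j(a,b)|\ge\lambda\text{ for some }j\in[J],\ b\in G\big]\le2s^4e^{-3k}=o(1),\tag{2}$$
since $e^3>2^4$.

**Taylor Approximation.** On $[-\lambda,\lambda]$, the Taylor polynomial of $\cos(2\pi u)$ of degree below $D$ has error at most
$$(2\pi\lambda)^D/D!\le(2\pi e\lambda/D)^D\le2^{-D}.$$
Rounding its coefficients to $\operatorname{poly}(D)$ bits gives a rational polynomial $P$ with error at most $2^{1-D}$ there. Put
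$$\widetilde N(a,G)=\frac1J\sum_{j=1}^J\sum_{b\in G}P(T_j(a,b)).$$
Outside the event in (2), we have $|\widetilde N-N^*|\le s2^{1-D}\le\frac18$, because $d\ge k$ gives $D\ge35k$. Together with (1), this shows that rounding $\widetilde N(a,G)$ to the nearest integer gives $N(a,G)$ with probability $1-o(1)$.

**Reduction to Matrix Multiplication.** We have $T_j(a,b)=u^j_a\cdot v^j_b$ for the following vectors of length $2dL$:
$$u^j_a=\Big(\big(\varphi^j_{a,i}(t)\big)_{i,t},\ \big(\mathbf 1[\alpha_i(a)=t]\big)_{i,t}\Big),\qquad v^j_b=\Big(\big(\mathbf 1[\beta_i(b)=t]\big)_{i,t},\ \big(\psi^j_{b,i}(t)\big)_{i,t}\Big).$$
Expand $P(u\cdot v)=\sum_\mu c_\mu u^\mu v^\mu$ over exponent vectors $\mu$ of total degree below $D$. Then
$$J\cdot\widetilde N(a,G)=\sum_{j,\mu}\big(c_\mu(u^j_a)^\mu\big)\Big(\sum_{b\in G}(v^j_b)^\mu\Big).$$
So all the values $\widetilde N(a,G)$ are obtained from one matrix product with inner dimension $R\le s^3\binom{2dL+D}{D}$. After clearing a common denominator, the entries have $\operatorname{poly}(W,\log n)$ bits.

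**Running Time.** Write $\Lambda=\log(cL)$. By our choice of $\varepsilon$,
$$\frac{60\log n}{\sqrt{C_0}\,\Lambda}\le D\le\frac{61\log n}{\sqrt{C_0}\,\Lambda}.$$
For large $C_0$, the lower bound gives $e(1+2dL/D)\le(cL)^2\sqrt{C_0}$. Hence
$$\log R\le3k+D\log\big(e(1+2dL/D)\big)\le3k+\frac{61(2+\log C_0)}{\sqrt{C_0}}\log n\le0.1\log n.$$

Thus both matrices can be built in time $n^{1.1}\operatorname{poly}(W,\log n)$. Their product splits into $s$ products of shape $\lceil n/s\rceil\times R\times\lceil n/s\rceil$. By Theorem 2.1, these take total time $(n^{2+o(1)}/s)\operatorname{poly}(W)$.

Finally, repeat the whole procedure $O(\log(nW))$ times, and take the majority value for each $(a,G)$. ∎

### 3.2 From Zero Scores to Maximum Scores

*Proof of Theorem 3.2.* Add $2^W$ to every table entry. This preserves the maximizers and puts all entries in $[0,2^{W+1})$.

Let $S_\ell$ be the score obtained by replacing each entry $w$ with $\lfloor w/2^\ell\rfloor$, and let $M_\ell(a)=\max_bS_\ell(a,b)$. Then $S_{W+1}=0$ and $S_0=S$. Moreover, $0\le S_\ell-2S_{\ell+1}\le2d$, so
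$$2M_{\ell+1}(a)\le M_\ell(a)\le2M_{\ell+1}(a)+2d.$$

Suppose all $M_{\ell+1}(a)$ are known. For each $r\in\{0,\dots,2d\}$, subtract $2M_{\ell+1}(a)+r$ from the first table of each $a$ in $S_\ell$, and apply Lemma 3.3. For each $a$, the largest $r$ that produces a zero gives $M_\ell(a)$ and a maximizer.

There are $O(dW)$ calls in total. Taking $C=2C_0$ completes the proof. ∎

**Reminder of Theorem 1.3.** *Max-IP takes $n^{2-1/O(c\log^2c)}\operatorname{poly}(W)$ time when $\sum_i\min(p_i,q_i)\le c\log n$. Under OVC, Mixed-Max-IP is not truly subquadratic for $d=\omega(\log n)$.*

*Proof.* In coordinate $i$, write the shorter of the two numbers in two's complement. Then $a_ib_i$ is a sum of $O(\min(p_i,q_i))$ terms, each a bit from one side times an integer from the other. So $a\cdot b$ is an $(O(c\log n),2)$-table score, and Theorem 3.2 gives parts 1 and 2.

For part 3, negate the first set of an OV instance and pad with zeros. The maximum inner product is 0 exactly when an orthogonal pair exists. ∎

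## 4 Exact $\ell_1$ Proximity and Threshold Circuits

### 4.1 Scores Determined by Comparisons

**Definition 4.1.** In a *comparison score*, each $a\in A$ has integers $x_{a,i},f^+_{a,i},f^-_{a,i}$, and each $b\in B$ has integers $y_{b,i},g^+_{b,i},g^-_{b,i}$, for $i\in[d]$. The score is
$$S(a,b)=\sum_{i=1}^d\begin{cases}f^+_{a,i}+g^+_{b,i}&\text{if }x_{a,i}\ge y_{b,i},\\ f^-_{a,i}+g^-_{b,i}&\text{otherwise.}\end{cases}$$
We call $x_{a,i}$ and $y_{b,i}$ the *keys*.

**Theorem 4.2.** Let $|A|,|B|\le n$ and $d\le c\log n$, and let $S$ be a comparison score with numbers of absolute value below $2^W$. Then a maximizer of $S(a,\cdot)$ can be found for every $a$ in time $n^{2-1/O(c\log^2c)}\operatorname{poly}(W)$, with error probability at most $n^{-5}$.

*Proof.* Let $L=\lceil C_1c^5\rceil$ for a large absolute constant $C_1$. Let $\varepsilon=1/(Cc\log^2(cL))$ be the saving in Theorem 3.2, and set
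$$h=\Big\lfloor\frac{\varepsilon\log n}{4\log L}\Big\rfloor,\qquad\text{so that}\qquad L^h=\Theta(n^{\varepsilon/4}).$$

**The Recursion.** A call has parameters $(Q,i,j)$. Here $Q\subseteq A\cup B$, and the elements of $Q$ carry labels in $[L]$ for the coordinates before $i$. We start with $(A\cup B,1,0)$.

- If $j=h$, evaluate all pairs in $Q$ directly.

- If $j<h$ and $i\le d$, sort $Q$ by its $i$-th keys, placing elements of $B$ first in case of ties. Cut the sorted list into consecutive buckets $Q_1,\dots,Q_L$, each of size at most $\lceil|Q|/L\rceil$. Call $(Q,i+1,j)$, using the bucket number as the $i$-th label. Also call $(Q_r,i,j+1)$ for every $r\in[L]$.

- If $j<h$ and $i=d+1$, apply Theorem 3.2 on $Q$ to the table score $S'$ with
$$f_{a,t}(\beta)=\begin{cases}f^+_{a,t}&\alpha_t(a)>\beta,\\ f^-_{a,t}&\alpha_t(a)<\beta,\\-8d2^W&\alpha_t(a)=\beta,\end{cases}\qquad g_{b,t}(\alpha)=\begin{cases}g^+_{b,t}&\alpha>\beta_t(b),\\ g^-_{b,t}&\alpha<\beta_t(b),\\0&\alpha=\beta_t(b).\end{cases}$$

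For each $a$, we evaluate $S$ on every candidate reported by a leaf, and keep the best.

**Correctness.** Consider a leaf of the last kind. If $a$ and $b$ have different labels in every coordinate, the labels determine all comparisons, and $S'(a,b)=S(a,b)$. Otherwise $S'(a,b)<-2d2^W$, which is below every value of $S$.

Let $b^*$ be optimal for $a$. Follow the pair down the recursion, entering a bucket whenever it contains both elements, and moving to the next coordinate otherwise. The pair reaches either a direct evaluation or a leaf where all its labels differ.

In the second case, the leaf returns some $b$ with $S'(a,b)\ge S(a,b^*)$. This forces $S'(a,b)=S(a,b)$, so $b$ is optimal.

**Running Time.** Put $\Gamma=\binom{d+h}{h}$. We have $d/h\le5Cc^2\log^3(cL)$. For large $C_1$, this gives $e(1+d/h)\le\sqrt L$ for all $c\ge2$. Therefore
$$\Gamma\le\big(e(1+d/h)\big)^h\le L^{h/2}\le n^{\varepsilon/8}.$$

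A call is specified by its current coordinate, the multiset of coordinates at which it entered buckets, and the buckets entered. So there are at most $(d+1)h\Gamma L^h=n^{3\varepsilon/8+o(1)}$ calls with $j<h$. Each costs at most $n^{2-\varepsilon}\operatorname{poly}(W,\log n)$.

There are at most $\Gamma L^h$ calls with $j=h$, each on at most $\lceil2n/L^h\rceil$ elements. Together they evaluate $O(\Gamma n^2/L^h)=O(n^{2-\varepsilon/8})$ pairs.

Since $\varepsilon=1/O(c\log^2c)$, the time bound follows. A union bound over the leaves gives the error bound. ∎

### 4.2 Applications

**Reminder of Theorem 1.4.** *Exact $\ell_1$ nearest neighbors, furthest neighbors and minimum spanning trees take $n^{2-1/O(c\log^2c)}\operatorname{poly}(W)$ time for $d\le c\log n$. Under OVC, the neighbor problems are not truly subquadratic for $d=\omega(\log n)$.*

*Proof.* Use the coordinates as keys, with $f^\pm_{a,i}=\pm a_i$ and $g^\pm_{b,i}=\mp b_i$. Then $S(a,b)=\|a-b\|_1$, and Theorem 4.2 finds furthest neighbors. Negating $f$ and $g$ gives nearest neighbors.

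For the spanning tree, run the $O(\log n)$ phases of Borůvka's algorithm. A phase needs, for every point, its nearest point in another component. Number the components in binary. For each bit position, find nearest neighbors in both directions between the two sides that this bit defines. Any two components are separated by some bit, so $O(\log n)$ calls per phase suffice.

For the lower bound, take an OV instance in dimension $d'$. Replace each bit $a_i$ by $(a_i,1-a_i,0)$, and each bit $b_i$ by $(b_i,0,1-b_i)$. The distance becomes $2d'-2a\cdot b$, so furthest neighbors decide OV. Complementing the second set makes the distance $d'+2a\cdot b$, so nearest neighbors do too. ∎

*Proof of Corollary 1.5.* By adding at most $n$ gates, we may assume the top gate reads only bottom gates. Let $A$ and $B$ be the assignments to the two halves of the variables, so each has $O(2^{n/2})$ elements.

Bottom gate $i$ tests $u_i\cdot a+v_i\cdot b\ge t_i$. Take the keys $x_{a,i}=u_i\cdot a$ and $y_{b,i}=t_i-v_i\cdot b$. Let $f^+_{a,i}$ be the weight of gate $i$ in the top gate, and set $f^-=g^+=g^-=0$.

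Then $S(a,b)$ is the weighted sum entering the top gate. Theorem 4.2 computes its maximum, which we compare with the top threshold. ∎

## 5 General Similarity Measures

This section assumes $\omega=2$ over $\mathbb Q$. We count arithmetic operations. Every intermediate number has $\operatorname{poly}(W,\log n)$ bits, since the algorithm has constantly many stages, and each fast matrix product adds $O(\log n)$ bits.

Call a matrix *monomial* if each row and each column has at most one nonzero entry.

### 5.1 Decomposing a Swap

**Lemma 5.1.** For every $\kappa>0$ there is $\lambda>0$ such that, for all large $M=2^\ell$, the swap $\Sigma:x\otimes y\mapsto y\otimes x$ on $\mathbb Q^M\otimes\mathbb Q^M$ can be written as
$$\Sigma=\sum_{\rho\le M^\kappa}O_\rho\otimes O'_\rho+UV.$$
Here all $O_\rho,O'_\rho$ are monomial, and $U$ has at most $M^{2-\lambda}$ columns. The entries have $\operatorname{poly}(\ell)$ bits, and the decomposition is computable in time $M^{4+o(1)}$.

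*Proof.* Write $\Sigma=\sigma_1\cdots\sigma_\ell$, where $\sigma_i$ exchanges the $i$-th bits of the two indices. On its four-dimensional space, $\sigma_i$ has eigenvalues $1,1,1,-1$.

Let $H=\sum_i(I-\sigma_i)/2$. In the product eigenbasis, $H$ is diagonal and $\Sigma=(-1)^H$. The eigenvalue of $H$ at a random basis vector is binomial with parameters $\ell$ and $1/4$.

Fix a small $\eta>0$. Let $P$ interpolate $(-1)^w$ at the integers $w$ with $|w-\ell/4|\le\eta\ell$, so that $\deg P\le2\eta\ell$. Then $\Sigma-P(H)$ is diagonal in the eigenbasis. By Theorem 2.2, it has at most $2M^2e^{-2\eta^2\ell}\le M^{2-\eta^2}$ nonzero eigenvalues. This gives $UV$, with $\lambda=\eta^2$.

The operator $P(H)$ is a linear combination of products of at most $2\eta\ell$ distinct $\sigma_i$. In terms of matrix units, $\sigma_i=\sum_{r,t\in\{0,1\}}E_{rt}\otimes E_{tr}$. So $P(H)$ is a sum of at most $\sum_{j\le2\eta\ell}\binom\ell j4^j$ tensor products of monomial matrices. For small $\eta$, this is at most $M^\kappa$. ∎

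### 5.2 Programs with Constantly Many Swaps

Let $M$ be a large power of two, let $N=M^{40}$, and let $Z\le M^{21}$. A *state* is a vector in $\mathbb Q^Z\otimes\mathbb Q^N\otimes\mathbb Q^N$. We call the three factors the *work*, *main* and *hidden* registers.

Write the main and hidden indices as 40 digits in base $M$. *Block $t$* is the pair formed by their $t$-th digits, and a *block swap* exchanges those two digits.

A *simple operator* has two stages:

1. It applies a monomial matrix to the work register. This matrix may depend arbitrarily on the main index.
2. It applies a fixed monomial matrix to each of the 80 digits.

A product of two simple operators is simple, and can be computed in $ZN\cdot M^{o(1)}$ time.

For $0<\lambda\le1$, a state is *$\lambda$-thin* if it is given as $U\phi$, where $U$ acts on one block and has at most $M^{2-\lambda}$ columns. The array $\phi$ has at most $ZN^2M^{-\lambda}$ entries.

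**Lemma 5.2.** Let $U\phi$ be $\lambda$-thin, let $\mathcal O$ be simple, and let $V$ act on one block and have at most $M^{2-\lambda}$ rows. Then $V\mathcal OU\phi$ can be computed in time $ZN^2M^{-\lambda+o(1)}$.

*Proof.* Choose two blocks that include those of $U$ and $V$. Call these blocks and the work register *inner*, and the other 38 blocks *outer*.

On the outer blocks, $\mathcal O$ is monomial. So each outer index of the output receives data from at most one outer index $(i,l)$ of the input, where $i$ is the main part and $l$ the hidden part. It receives a scalar multiple of $T_i\phi_{i,l}$.

The matrix $T_i$ does not depend on $l$, and it has at most $p=ZM^{4-\lambda}$ rows and columns. Each entry of $T_i$ is a sum of at most $M^2$ terms. So all the $T_i$ can be built in time $M^{38}\cdot Z^2M^{10}\cdot M^{o(1)}\le ZN^2/M$.

For each $i$, we multiply $T_i$ by the $M^{38}$ vectors $\phi_{i,l}$. Since $p\le M^{38}$ and $\omega=2$, this costs $pM^{38+o(1)}$. Summing over the $M^{38}$ values of $i$ gives $ZM^{80-\lambda+o(1)}$. ∎

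Let $V_0$ be the map that sums over the hidden digit of block 1. It has $M$ rows.

**Lemma 5.3.** For every integer $\tau\ge0$ and every $0<\lambda\le1$, there is $\gamma(\tau,\lambda)\in(0,\frac12]$ with the following property. Given a $\lambda$-thin state $U\phi$, simple operators $\mathcal O_0,\dots,\mathcal O_\tau$ and block swaps $\Sigma_1,\dots,\Sigma_\tau$, we can compute
$$V_0\,\mathcal O_\tau\Sigma_\tau\cdots\mathcal O_1\Sigma_1\mathcal O_0\,U\phi$$
in time $O(ZN^2M^{-\gamma(\tau,\lambda)})$.

*Proof.* We use induction on $\tau$, for all $\lambda$ at once. For $\tau=0$, Lemma 5.2 gives $\gamma=\lambda/2$.

For $\tau\ge1$, let $\gamma_1=\gamma(\tau-1,\lambda)$. Apply Lemma 5.1 to $\Sigma_1$ with $\kappa=\gamma_1/2$. We obtain at most $M^{\gamma_1/2}$ product terms, and an error $U'V'$ of inner dimension at most $M^{2-\lambda'}$ for some $0<\lambda'\le1$.

- Each product term merges with $\mathcal O_0$ and $\mathcal O_1$ into one simple operator. This leaves $\tau-1$ swaps and the same input state. By induction, all product terms together cost $O(ZN^2M^{-\gamma_1/2})$.

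- For the error term, compute $\phi'=V'\mathcal O_0U\phi$ by Lemma 5.2, in time $ZN^2M^{-\min(\lambda,\lambda')+o(1)}$. The state $U'\phi'$ is $\lambda'$-thin, and $\tau-1$ swaps remain. By induction, the rest costs $O(ZN^2M^{-\gamma(\tau-1,\lambda')})$.

So we may take $\gamma(\tau,\lambda)=\min\{\gamma_1/2,\ \lambda/2,\ \lambda'/2,\ \gamma(\tau-1,\lambda')\}$. ∎

### 5.3 From Lists to Programs

**Reminder of Theorem 1.6.** *If $\omega=2$, then for fixed $K$ and $m\le n^{1/3}$, all the values $F(a)=\sum_bv_b\prod_{j\le K}x_{a,j}(h_j(b))$ can be computed in truly subquadratic time.*

*Proof.* Choose a power of two $M$ such that $N=M^{40}=\Theta(n^{2/3})$.

**Arranging the List.** For each $j$, split every level set of $h_j$ into as few *chunks* of size at most $\lfloor N/K\rfloor$ as possible. For each $j$ there are at most $Z=O(n^{1/3})$ chunks, and $Z\le M^{21}$. Let $z_j(b)\in[Z]$ be the chunk containing $b$.

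Each $b$ shares a chunk with fewer than $N$ other elements. So greedy coloring, in $O(nN)$ time, partitions the elements into groups $B_1,\dots,B_N$ such that every $z_j$ is injective on every group.

**The Matrices.** Define the following monomial $Z\times Z$ matrices.

- $X_{a,j}$ is diagonal. Its $z$-th entry is the value of $x_{a,j}$ at the common label of chunk $z$ of $h_j$, or zero if there is no such chunk.
- $Y_{l,0}$ is diagonal, with entry $v_b$ at position $z_1(b)$ for each $b\in B_l$, and zeros elsewhere.
- For $1\le j<K$, the matrix $Y_{l,j}$ maps $e_{z_j(b)}$ to $e_{z_{j+1}(b)}$ for each $b\in B_l$, and maps all other basis vectors to zero.

Following each $b$ through the product gives
$$F(a)=\sum_{l=1}^N\mathbf 1^{\mathsf T}X_{a,K}\,Y_{l,K-1}\,X_{a,K-1}\cdots Y_{l,1}\,X_{a,1}\,Y_{l,0}\,\mathbf 1.$$

**The Program.** Process the indices $a$ in batches of $N$. Start from the all-ones state, which is 1-thin, with $l$ in the main register and $a$ in the hidden register.

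Apply $Y_{l,0}$, swap the two registers, apply $X_{a,1}$, swap again, and continue until $X_{a,K}$ has been applied. Each matrix depends only on the current main index, so each step is a simple operator. There are $40(2K-1)$ block swaps in total.

At the end, $a$ is in the main register. Lemma 5.3 computes $V_0$ applied to the final state. Summing the result over the work register and the remaining hidden digits gives $F(a)$.

With $\gamma=\gamma(40(2K-1),1)$, the cost over all batches is
$$O\big((n/N)\cdot ZN^2M^{-\gamma}\big)=O(n^{2-\gamma/60}).\qquad∎$$

*Proof of Corollary 1.7.* For part 1, cut every $b\in B$ into $K=O(c)$ pieces $b^1,\dots,b^K$, short enough that there are at most $n^{1/3}$ possible pieces. Then
$$\mathsf{LCS}(a,b)=\max_{a=a^1\cdots a^K}\ \sum_{j=1}^K\mathsf{LCS}(a^j,b^j),$$
where the pieces $a^j$ may be empty. The same identity holds for edit distance, with a minimum.

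Enumerate the cut positions in $a$ and the values $t_1,\dots,t_K$ of the summands. There are $n^{o(1)}$ choices. For each choice, use Theorem 1.6 with the tables $x_{a,j}(y)=\mathbf 1[\mathsf{LCS}(a^j,y)=t_j]$ to count the matching $b$ for every $a$. The best $\sum_jt_j$ with a nonzero count is the optimum for $a$.

For part 2, let $m=\lfloor n^{1/3}\rfloor$. Write the exponent of the $b$-th term as $\sum_{j\le K}(h_j(b)-1)m^{j-1}$, with $K=O(c)$. For an evaluation point $\xi_a$, let $x_{a,j}(t)$ be the residue of $\xi_a^{(t-1)m^{j-1}}$. Apply Theorem 1.6 and reduce the results. ∎

## 6 Future Works

- Can the assumption $\omega=2$ be removed? It is used only in Lemma 5.2. The bound $\omega(1,k,1)\le1+k+\frac1{4k}$ [Uzn26] loses more there than our induction gains.

- Can Theorem 1.4 be extended to the real RAM? Our frequencies and our scaling step both use the bits of the input.

- Can the saving in Theorem 1.4 be raised to $\Omega(1/\log c)$, as for OV [AWY15]? Would a refutation of OVC give a saving independent of $c$ for $\ell_1$, as it does for $\ell_\infty$ through [Cha17]?

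## References

- [ACW16] J. Alman, T. M. Chan, R. Williams. Polynomial representations of threshold functions and algorithmic applications. FOCS 2016.
- [AW15] J. Alman, R. Williams. Probabilistic polynomials and Hamming nearest neighbors. FOCS 2015.
- [AW17] J. Alman, R. Williams. Probabilistic rank and matrix rigidity. STOC 2017.
- [AWY15] A. Abboud, R. Williams, H. Yu. More applications of the polynomial method to algorithm design. SODA 2015.
- [Cha17] T. M. Chan. Orthogonal range searching in moderate dimensions: k-d trees and range trees strike back. SoCG 2017.
- [Che18] L. Chen. On the hardness of approximate and exact (bichromatic) maximum inner product. arXiv:1802.02325.
- [Cop82] D. Coppersmith. Rapid multiplication of rectangular matrices. SIAM J. Comput., 1982.
- [Fis26] N. Fischer. The hyperclique hypothesis is false. arXiv:2611.03880.
- [Gas26] S. Gaspers. A refutation of #ETH via Ring CSPs, and its algorithmic consequences. arXiv:2612.34699.
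- [GBT84] H. Gabow, J. Bentley, R. Tarjan. Scaling and related techniques for geometry problems. STOC 1984.
- [IPS13] R. Impagliazzo, R. Paturi, S. Schneider. A satisfiability algorithm for sparse depth two threshold circuits. FOCS 2013.
- [RT87] P. Raghavan, C. Thompson. Randomized rounding. Combinatorica, 1987.
- [Sri13] S. Srinivasan. On improved degree lower bounds for polynomial approximation. FSTTCS 2013.
- [SXY26] B. Saha, Y. Xu, C. Ye. Furthest pair requires quadratic time in superconstant dimension under SETH. arXiv:2606.25887.
- [Tam16] S. Tamaki. A satisfiability algorithm for depth two circuits with a sub-quadratic number of symmetric and threshold gates. ECCC, 2016.
- [Uzn26] P. Uznański. Rectangular matrix multiplication from polynomial products. arXiv:2610.10494.
- [VW13] V. Vassilevska Williams, R. Williams. Finding, minimizing, and counting weighted subgraphs. SIAM J. Comput., 2013.
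- [Wil05] R. Williams. A new algorithm for optimal 2-constraint satisfaction and its implications. Theoret. Comput. Sci., 2005.
- [Wil14] R. Williams. Faster all-pairs shortest paths via circuit complexity. STOC 2014.
- [Wil18] R. Williams. On the difference between closest, furthest, and orthogonal pairs. SODA 2018.
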